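\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\renewcommand*{\S}{\mathbb{S}}
\newcommand*{\F}{\mathcal{F}}
\newcommand*{\X}{\mathcal{X}}
\newcommand*{\D}{\mathcal{D}}
\newcommand*{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{The large frequencies of the Thin Obstacle Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the frequencies of homogeneous solutions to the thin obstacle problem in $\R^n$, $n\ge3$. As $m\to+\infty$ along odd integers, the fractional parts of the frequencies in $(m,m+1)$ converge to a whole interval $[\delta_n,1]$, with $0<\delta_n<\frac12$. For every odd $m\ge3$ there are frequencies in $(m,m+1)$ on both sides of $m+\frac12$; in particular there is one in $(3,\frac72)$.

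We also find the size of the frequency gaps around the integers. They are bounded below at odd integers, and have order $m^{-1/4}$ at the even integer $m+1$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The thin obstacle problem}
We consider continuous functions $u\colon\R^n\to\R$, even in $x_n$, such that
\begin{equation}\label{eq:TOP}
\begin{cases}
\triangle u=0&\text{in }\{x_n>0\},\\
u\ge0,\quad u_n\le0,\quad u\,u_n=0&\text{on }\{x_n=0\},
\end{cases}
\end{equation}
where the derivative $u_n$ is taken from above. A number $\mu>0$ is a \emph{frequency} if \eqref{eq:TOP} has a nonzero $\mu$-homogeneous solution, and $\F_n$ denotes the set of frequencies. These are the possible vanishing orders of a solution at a contact point.

Adding a dummy variable gives $\F_n\subset\F_{n+1}$. The set $\F_2$ consists of the positive integers and of the numbers $m+\frac12$ with $m$ odd. Franceschini--Savin \cite{FS,FS2} proved that $\F_n$ does not meet $(m,m+1)$ when $m$ is even. What remains to be understood are the sets
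\[
A_{n,m}:=\{\delta\in(0,1):\ m+\delta\in\F_n\},\qquad m\text{ odd}.
\]
The main theorem of \cite{FS} provides, for each odd $m$, a solution in $\R^3$ with $m$-fold rotational symmetry and frequency $\bar\mu_m\in(m,m+1)$, and shows that $\bar\mu_m-m\to1$. Hence $A_{3,m}\ne\{\frac12\}$ for large $m$.

\subsection{Main results}
From now on $m$ is an odd positive integer, and limits in $m$ are taken along odd integers.

\begin{theorem}\label{thm:main}
Let $n\ge3$.
\begin{itemize}
\item[(a)] For every odd $m\ge3$, the set $\F_n$ meets both $(m,m+\frac12)$ and $(m+\frac12,m+1)$.
\item[(b)] There is $\delta_n\in(0,\frac12)$ such that, in the Hausdorff distance,
\[
A_{n,m}\to[\delta_n,1]\qquad\text{as }m\to+\infty .
\]
\end{itemize}
\end{theorem}

The range of $m$ in (a) is optimal, because $A_{n,1}=\{\frac12\}$ by Athanasopoulos--Caffarelli--Salsa \cite{ACS}. A variational formula for $\delta_n$ is given in Remark \ref{rem:delta}.

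The second result describes how close a frequency can be to an integer.

\begin{theorem}\label{thm:gaps}
For $n\ge3$ there is $c_n>0$ such that
\[
A_{n,m}\subset[c_n,\,1-c_nm^{-1/4}]\qquad\text{for all odd }m.
\]
The exponent $1/4$ is optimal for every $n\ge3$, since
\begin{equation}\label{eq:sharp}
1-\sup A_{3,m}=\big(\sqrt2\,\pi^{-3/4}+o(1)\big)\,m^{-1/4}.
\end{equation}
\end{theorem}

Finally, call a solution in $\R^3$ \emph{$N$-symmetric} if it is invariant under the rotation of angle $2\pi/N$ about the $x_3$-axis.

\begin{theorem}\label{thm:sym}
Let $n=3$ and let $m$ be odd.
\begin{itemize}
\item[(a)] A nonzero $N$-symmetric homogeneous solution with frequency in $(m,m+1)$ exists if and only if $N$ is odd and $N\le m$.
\item[(b)] If moreover $N>m/3$, this solution is unique up to rotations and positive multiples. Its frequency $\mu_{m,N}$ is strictly increasing in $N$ for $N>m/2$. In particular $A_{3,m}$ has at least $(m+1)/4$ elements.
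\item[(c)] We have $\bar\mu_m=\mu_{m,m}>m+\frac12$ for every odd $m\ge3$, and $m+1-\bar\mu_m$ has the asymptotics \eqref{eq:sharp}.
\end{itemize}
\end{theorem}

\subsection{Comments}
To our knowledge, the only non-2D frequencies known so far are those of \cite{FS}. That paper shows that $1$, besides $\frac12$, is a limit point of the sets $A_{n,m}$, and Theorem \ref{thm:main} finds all the limit points. In \cite{FS} the inequality $\bar\mu_m\ne m+\frac12$ is proved for large $m$ by compactness, and is supported by numerics for small $m$. Section 4 of \cite{FS} contains the existence part of Theorem \ref{thm:sym}(a) in the range $N\le m\le(1+\gamma)N$, with $\gamma$ small. We are not aware of earlier examples of frequencies in $(m,m+\frac12)$.

By Colombo--Spolaor--Velichkov \cite{CSV} and Savin--Yu \cite{SY1}, each integer is isolated in $\F_n$, with a gap that depends on the integer; see also Carducci--Velichkov \cite{CV} and Carducci--Colombo \cite{CC}. The examples of \cite{FS} show that the gaps at large even integers tend to zero. Theorem \ref{thm:gaps} gives the rate, and shows that the gaps at odd integers do not shrink.

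Our method is variational. We write \eqref{eq:TOP} as an eigenvalue problem on the cone of nonnegative functions on the equator. Abstract problems of this type have been studied, among others, by Miersemann \cite{Mi} and Quittner \cite{Q}. The cone is not invariant under $f\mapsto-f$, but it is invariant under the antipodal map, and this allows us to use the cohomological index of Fadell--Rabinowitz \cite{FR}. We estimate the index by cutting and gluing, an idea that comes from the nonlinear Weyl laws of Gromov \cite{G}, Liokumovich--Marques--Neves \cite{LMN} and Mazurowski \cite{Ma}.

Unlike \cite{FS}, we do not describe the contact sets of our solutions. We also leave open whether $\F_n$ is discrete, and whether $\delta_n\to0$ as $n\to+\infty$.

\subsection{Structure of the paper}
Section \ref{sec:existence} sets up the variational problem and proves Theorem \ref{thm:main}(a) and Theorem \ref{thm:gaps}. Theorem \ref{thm:main}(b) is proved in Section \ref{sec:asymptotics}, and Theorem \ref{thm:sym} in Section \ref{sec:sym}. Two computations with spherical harmonics are collected in Section \ref{sec:symbols}.

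\section{Proof of Theorems \ref{thm:main}(a) and \ref{thm:gaps}}\label{sec:existence}
\subsection{Notation and the Dirichlet-to-Neumann map}
We set
\[
d:=n-2,\qquad \mu=m+\delta,\quad\delta\in(0,1),\qquad\tau:=\tan\tfrac{\pi\delta}2 .
\]
Let $\S:=\S^{n-1}\cap\{x_n=0\}$ be the equator, a sphere of dimension $d$. For $n=3$ we parametrize it by the angle $\theta$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2(\S)$, and $f=\sum_{k\ge0}f_k$ for the expansion in spherical harmonics. We also put
\[
\check f(x):=f(-x),\qquad K:=\{f\in H^{1/2}(\S):f\ge0\}.
\]
In this section $c$ and $C$ are positive constants depending only on $n$.

The Dirichlet eigenvalues of the hemisphere correspond to integer homogeneities. So each $f\in H^{1/2}(\S)$ is the trace of a unique $\mu$-homogeneous harmonic function $u$ in $\{x_n>0\}$ with locally finite energy. Define
\[
\Lambda_\mu f:=-u_n|_{\S},\qquad Q_\mu(f):=\langle\Lambda_\mu f,f\rangle .
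\]
The weak form of \eqref{eq:TOP} for $u$ is
\begin{equation}\label{eq:weak}
f\in K,\qquad\Lambda_\mu f\ge0,\qquad Q_\mu(f)=0,
\end{equation}
and weak solutions are $C^{1,1/2}$ up to the thin space \cite{AC}. We call a nonzero $f$ satisfying \eqref{eq:weak} a \emph{solution with frequency $\mu$}.

Let $G(x):=\Gamma(x+\frac12)/\Gamma(x)$. Log-convexity of $\Gamma$ and the identity $G(x)G(x+\frac12)=x$ show that $G$ is increasing on $(0,\infty)$ and that
\begin{equation}\label{eq:G}
x-\tfrac12\le\frac{x^2}{x+1/2}\le G(x)^2\le x\qquad\text{for }x>0.
\end{equation}

\begin{proposition}[The symbol]\label{prop:symbol}
We have $\Lambda_\mu f=\sum\lambda_kf_k$, where
\[
\lambda_k=\lambda_k(\mu)=\begin{cases}
w_k/\tau&\text{if $k<m$ is even},\\
-\tau w_k&\text{if $k\le m$ is odd},\\
2G\big(\frac{k+\mu+d}2\big)G\big(\frac{k-\mu}2\big)&\text{if }k>m,
\end{cases}
\]
and $w_k:=2G\big(\frac{k+\mu+d}2\big)G\big(\frac{\mu-k+1}2\big)$. Moreover:
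\begin{itemize}
\item[(a)] $c\sqrt m\le w_k\le Cm$ for $k\le m$; $w_k\ge cm$ for $k\le m/2$; $w_{k+2}<w_k$ for $k\le m-2$; and $\lambda_k\ge ck$ for $k>2m$.
\item[(b)] Each $\lambda_k$ is strictly decreasing in $\mu\in(m,m+1)$. For fixed $m$, $\lambda_k-k$ is bounded for $k>m$, uniformly in $\mu$.
\item[(c)] For fixed $\delta$, and uniformly in $k$,
\[
\frac{\lambda_k}m=\sqrt{(\xi^2-1)_+}+\sigma_k\sqrt{(1-\xi^2)_+}+O(m^{-1/2}),\qquad\xi:=\frac km,
\]
where $\sigma_k=1/\tau$ for even $k$ and $\sigma_k=-\tau$ for odd $k$.
\end{itemize}
\end{proposition}

The proof is in Section \ref{sec:symbols}. Note that the only negative modes are the odd $k\le m$. By (b), $Q_\mu(f)$ is strictly decreasing in $\mu$ for $f\neq0$, and $\mu\mapsto Q_\mu$ is continuous in the norm of quadratic forms on $H^{1/2}(\S)$. The same continuity holds on $H^{-1/2}(\S)$ for the dual form
\[
Q^*_\mu(g):=\langle\Lambda_\mu^{-1}g,g\rangle=\sum\lambda_k^{-1}\|g_k\|^2 .
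\]

\subsection{Existence of solutions}
A single test function is enough to produce a solution.

\begin{proposition}\label{prop:var}
Let $\mu\in(m,m+1)$.
\begin{itemize}
\item[(a)] If $Q_\mu(f)<0$ for some $f\in K$, there is a solution with frequency in $(m,\mu)$.
\item[(b)] If $Q^*_\mu(g)<0$ for some nonnegative $g\in H^{-1/2}(\S)$, there is a solution with frequency in $(\mu,m+1)$.
\end{itemize}
If $n=3$ and the test function is $N$-symmetric, the solution can be taken $N$-symmetric.
\end{proposition}

\begin{proof}
For $\nu\in(m,m+1)$ let $e(\nu):=\inf\{Q_\nu(f):f\in K,\ \int f=1\}$. Competitors are probability densities, so $\|f_k\|$ is bounded in terms of $k$ and $n$. Thus $Q_\nu$ is coercive on the set of competitors, locally uniformly in $\nu$. It is weakly lower semicontinuous because its negative part has finite rank. Hence the infimum is attained and $e$ is continuous.

As $\nu\to m^+$ we have $\lambda_0\to+\infty$, while the negative $\lambda_k$ tend to zero. So $e(\nu)\to+\infty$. Since $e(\mu)<0$, there is $\nu\in(m,\mu)$ with $e(\nu)=0$. Then $Q_\nu\ge0$ on $K$, and a minimizer $f$ has $Q_\nu(f)=0$. Differentiating $Q_\nu(f+t\phi)\ge0$ at $t=0^+$, for $\phi\in K$, gives $\Lambda_\nu f\ge0$. This is \eqref{eq:weak}.

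For (b) we minimize $Q_\nu^*$ among the probability measures in $H^{-1/2}(\S)$. As $\nu\to(m+1)^-$ we have $1/\lambda_0\to+\infty$, while the negative $1/\lambda_k$ tend to zero. The same argument gives $\nu\in(\mu,m+1)$ and a nonzero $g\ge0$ with $Q^*_\nu(g)=0$ and $f:=\Lambda_\nu^{-1}g\ge0$. This $f$ satisfies \eqref{eq:weak}.

In the symmetric case we minimize among symmetric competitors. The first variation inequality extends to all $\phi\geq0$ by averaging over the rotations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
It suffices to treat $n=3$. Let $m\ge3$ and $\mu=m+\frac12$, so that $\tau=1$.

\emph{A frequency below $\mu$.} Use coordinates $(x,y,z)$, with $z\ge0$, and set
\[
r^2:=x^2+z^2,\qquad u_\nu:=\operatorname{Re}(x+iz)^\nu,\qquad\kappa:=\tfrac1{2(\mu-1)}.
\]
Since $\triangle(r^2u_{\mu-2})=4(\mu-1)u_{\mu-2}$, the $\mu$-homogeneous function
\[
U:=(1+\kappa)u_\mu+2y\,u_{\mu-1}+(y^2-\kappa r^2)u_{\mu-2}
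\]
is harmonic in $\{z>0\}$. On $\{z=0\}$ we compute
\[
U=x_+^{\mu-2}(x+y)^2,\qquad
-U_z=(-x)_+^{\mu-3}\big[(\mu+2\kappa)r^2-2(\mu-1)ry+(\mu-2)y^2\big].
\]
So $f:=U|_\S$ belongs to $K$ and $Q_\mu(f)=0$. However, at $y=\frac{\mu-1}{\mu-2}\,r$ the bracket equals
\[
\Big(\frac1{\mu-1}-\frac1{\mu-2}\Big)r^2<0 .
\]
Hence there is $\phi\in K$ with $\langle\Lambda_\mu f,\phi\rangle<0$. Then $Q_\mu(f+t\phi)<0$ for small $t>0$, and Proposition \ref{prop:var}(a) applies.

\emph{A frequency above $\mu$.} By \eqref{eq:G} and $G(\frac34)=0.7396\ldots$, for $m\ge3$ we have
\[
\lambda_0\ge\mu,\qquad\lambda_{2m}\ge\sqrt{(3m+\tfrac12)(m-\tfrac32)}\ge\mu,\qquad w_m\le1.48\sqrt{m+\tfrac34}.
\]
Thus $g:=4(1+\cos m\theta)^2=6+8\cos m\theta+2\cos2m\theta$ satisfies
\begin{equation}\label{eq:above}
\frac{Q^*_\mu(g)}{2\pi}=\frac{36}{\lambda_0}-\frac{32}{w_m}+\frac2{\lambda_{2m}}\le\frac{38}{m+\frac12}-\frac{32}{1.48\sqrt{m+\frac34}}<0 .
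\end{equation}
The last inequality holds for $m=3$, and hence for all $m\ge3$. We conclude by Proposition \ref{prop:var}(b).
\end{proof}

\begin{remark}
For $m=3$ the three terms of $U$ are those used by Savin--Yu \cite{SY2} to describe half-space solutions. They found that the conditions $u\ge0$ and $u_n\le0$ define two different ellipses in the space of coefficients. Our $U$ lies in the first and not in the second.
\end{remark}

\subsection{Non-existence of solutions --- Proof of Theorem \ref{thm:gaps}}
The low even modes of a nonnegative function control its other modes of comparable degree. This is a version of Wiener's majorant argument, see \cite{Sh}.

\begin{lemma}\label{lem:wiener}
If $f\in L^2(\S)$ is nonnegative, then
\[
\sum_{k\le2m}\|f_k\|^2\le C\,P(f),\qquad\text{where}\quad P(f):=\sum_{k\le m/2,\ k\text{ even}}\|f_k\|^2 .
\]
\end{lemma}

\begin{proof}
We use twice Bernstein's inequality: $|\nabla_\S Y|\le k\max_\S|Y|$ for polynomials $Y$ of degree $k$.

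Let $T$ be the average over geodesic balls of radius $1/(4m)$. Its eigenvalue in degree $k$ is the mean of the zonal harmonic, normalized to have maximum $1$ at its pole, over such a ball centered at the pole. For $k\le2m$ this is at least $\frac12$. So
\[
\sum_{k\le2m}\|f_k\|^2\le4\|Tf\|^2\le Cm^d\iint_{\dist(x,y)\le1/(2m)}f(x)f(y).
\]
Let $D(x,y)$ be the reproducing kernel in $L^2(\S)$ of the homogeneous polynomials of degree $\ell:=\lfloor m/4\rfloor$. Then $|D|\le D(x,x)=:M$, with $M\ge cm^d$, and $D\ge M/2$ when $\dist(x,y)\le1/(2m)$. Since $f\ge0$, the right-hand side above is at most $C\iint M^{-1}D(x,y)^2f(x)f(y)$.

The zonal kernel $D^2/M$ is nonnegative and has integral $1$ in each variable, so it defines an operator of norm at most $1$. It is also an even polynomial of degree at most $m/2$ in each variable. Hence the last integral is at most $P(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
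Let $f$ be a solution with frequency $m+\delta$ and let $g:=\Lambda_\mu f\ge0$. Both $P(f)$ and $P(g)$ are positive. By Proposition \ref{prop:symbol}(a) and Lemma \ref{lem:wiener},
\[
0=Q_\mu(f)\ge\Big(\frac{cm}\tau-C\tau m\Big)P(f),\qquad
0=Q^*_\mu(g)\ge\Big(\frac{c\tau}m-\frac C{\tau\sqrt m}\Big)P(g).
\]
Thus $c\le\tau\le Cm^{1/4}$, which is the first assertion.

Now let $n=3$. Since $1-\delta=\frac2\pi\arctan\frac1\tau$, \eqref{eq:sharp} is equivalent to
\begin{equation}\label{eq:sharptau}
\sup_{\delta\in A_{3,m}}\frac{\tau^2}{\sqrt m}\to\frac2{\sqrt\pi}.
\end{equation}
Only sequences with $\delta\to1$ matter. Along them $w_0\sim m$ and $w_m\sim2G(1)\sqrt m=\sqrt{\pi m}$.

For the lower bound in \eqref{eq:sharptau}, fix $t>0$ with $t^2<2/\sqrt\pi$ and define $\mu$ by $\tau=tm^{1/4}$. Test with the Fej\'er kernel $g=\sum_{|j|<J}(1-|j|/J)e^{ijm\theta}\ge0$. If $J$ is a large fixed number, then
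\begin{equation}\label{eq:fejer}
m^{3/4}\,\frac{Q_\mu^*(g)}{2\pi}=m^{3/4}\Big(\frac\tau{w_0}-\frac{2(1-\frac1J)^2}{\tau w_m}+O\big(\tfrac Jm\big)\Big)\to t-\frac{2(1-\frac1J)^2}{t\sqrt\pi}<0 .
\end{equation}
For $m$ large, Proposition \ref{prop:var}(b) gives a solution with $\tau>tm^{1/4}$.

For the upper bound, let again $g=\Lambda_\mu f$ with $f$ a solution, and put $\hat g(k):=(2\pi)^{-1/2}\int ge^{-ik\theta}$. With $\ell=\lfloor m/4\rfloor$ and $a_j:=(1-\frac{|j|}{\ell+1})_+$, the kernel $F(\theta):=\frac1{2\pi}\sum a_je^{2ij\theta}$ is nonnegative. Therefore
\[
\sum_ja_j|\hat g(m+2j)|^2=\iint F(\theta-\theta')e^{im(\theta-\theta')}g(\theta)g(\theta')\le\sum_ja_j|\hat g(2j)|^2\le P(g).
\]
Fix $\eps\in(0,\frac12)$. It follows that the sum of $\|g_k\|^2$ over odd $k\in((1-\eps)m,m]$ is at most $2P(g)/(1-2\eps)$. For these $k$ we use $w_k\ge w_m$. For odd $k\le(1-\eps)m$ we use Lemma \ref{lem:wiener} and the bound $w_k\ge\sqrt\eps\,m$, which follows from \eqref{eq:G}. For even $k<m$ we use $w_k\le w_0$. Then $Q^*_\mu(g)=0$ gives
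\[
\frac\tau{w_0}\le\frac1\tau\Big(\frac2{(1-2\eps)w_m}+\frac C{\sqrt\eps\,m}\Big).
\]
Letting $m\to+\infty$ and then $\eps\to0$ proves \eqref{eq:sharptau}.
\end{proof}

\section{Asymptotics for $m\to+\infty$}\label{sec:asymptotics}
We prove Theorem \ref{thm:main}(b) with
\[
\delta_n:=\liminf_{m\to+\infty}\ \inf A_{n,m}.
\]
Theorem \ref{thm:gaps} gives $\delta_n>0$. To see that $\delta_n\le\delta_3<\frac12$, take $n=3$ and $f=16(1+\cos N\theta)^4$, where $N$ is odd and $N/m\to\frac12$. The coefficients of $e^{\pm ijN\theta}$ in $f$, for $j=0,\dots,4$, are $70,56,28,8,1$. By Proposition \ref{prop:symbol}(c),
\[
\frac{Q_{m+\delta}(f)}{2\pi N}\to\frac{9800}\tau-6272\sqrt3\,\tau+128\sqrt5+4\sqrt3 .
\]
This is negative for $\tau=1$, hence also for some $\delta<\frac12$, and Proposition \ref{prop:var}(a) applies.

It remains to show that every interval $[\delta,\delta']\subset(\delta_n,1)$, with $\delta<\delta'$, meets $A_{n,m}$ for all large $m$. For a closed set $\Omega=-\Omega\subset\S$ define
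\[
\X_m(\delta,\Omega):=\{f\in K:\ \supp f\subset\Omega,\ Q_{m+\delta}(f)<0\},\qquad\X_m(\delta):=\X_m(\delta,\S).
\]
These sets increase with $\delta$. The involution $f\mapsto\check f$ acts freely on them, because $Q_\mu\ge0$ on even functions. We show that their index can change only at a frequency, and that it does change across $[\delta,\delta']$.

\subsection{The index}
Let $X$ be a metric space with a free involution, and let $w_X\in H^1(X/\Z_2;\Z_2)$ be the class of the double cover $X\to X/\Z_2$ in singular cohomology. The cohomological index (cf.\ \cite{FR}) is $\ind X:=\inf\{k\ge0:w_X^k=0\}$, so that $\ind X=0$ only for $X=\emptyset$. It has the following properties.
\begin{itemize}
\item[(I1)] If there is a continuous equivariant map $X\to Y$, then $\ind X\le\ind Y$.
\item[(I2)] $\ind(\R^J\setminus\{0\})=J$, for the involution $v\mapsto-v$.
\item[(I3)] If $X=U\cup V$ with $U,V$ open and invariant, then $\ind X\le\ind U+\ind V$.
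\item[(I4)] If the map in (I1) is homotopic to a constant (not necessarily equivariantly), $Y\neq\emptyset$ and $\ind X<\infty$, then $\ind Y\ge\ind X+1$.
\end{itemize}
The first three are standard. For (I4), call the map $\phi$ and assume $k:=\ind X\ge1$. If $w_Y^k=0$, the Gysin sequence shows that $w_Y^{k-1}$ is the transfer of a class $a\in H^{k-1}(Y;\Z_2)$. Then $w_X^{k-1}$ is the transfer of $\phi^*a$. This class is pulled back from a point, hence from $X/\Z_2$, so its transfer is zero. This contradicts $w_X^{k-1}\ne0$.

Projecting on the odd harmonics of degree at most $m$, we see from (I1) and (I2) that $\ind\X_m(\delta)$ is finite.

\begin{lemma}[Deformation]\label{lem:deform}
If $\delta\in(0,1)\setminus A_{n,m}$, then $\ind\X_m(\cdot)$ is constant near $\delta$.
\end{lemma}

\begin{proof}
Endow $H^{1/2}(\S)$ with the product $(f,h):=\sum(k+1)\langle f_k,h_k\rangle$ and its norm $|\cdot|$. By Proposition \ref{prop:symbol}(b), $\langle\Lambda_\mu f,h\rangle=(f-Tf,h)$ with $T$ compact. Let $\Pi$ be the nearest point projection on $K$, and set $v(f):=\Pi Tf-f$ for $f\in K$. The map $v$ is Lipschitz, equivariant and positively $1$-homogeneous, and $v(f)=0$ is equivalent to \eqref{eq:weak}. Since $\mu\notin\F_n$ and $T$ is compact, there is $\kappa>0$ such that $|v(f)|\ge\kappa|f|$ on $K$.

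The variational inequality for $\Pi$ gives
\[
(f-Tf,v)=-|v|^2+(\Pi Tf-Tf,\Pi Tf-f)\le-|v|^2 .
\]
So for a small fixed $s\in(0,1)$ the function $f+sv(f)\in K$ satisfies
\[
Q_\mu(f+sv)\le Q_\mu(f)-s|v|^2\le Q_\mu(f)-s\kappa^2|f|^2 .
\]
By continuity in $\mu$, for small $\eps>0$ we get $Q_{\mu-\eps}(f+sv)\le Q_{\mu+\eps}(f)$ for all $f\in K$. Thus $f\mapsto f+sv(f)$ maps $\X_m(\delta+\eps)$ into its subset $\X_m(\delta-\eps)$, and we conclude by (I1).
\end{proof}

Theorem \ref{thm:main}(b) is therefore a consequence of the next statement.

\begin{proposition}[Growth of the index]\label{prop:growth}
Let $\delta_n<\delta<\delta'<1$. There is $c>0$ such that, for all large $m$,
\[
\ind\X_m(\delta')\ge\ind\X_m(\delta)+c\,m^d .
\]
\end{proposition}

The idea is that a small increase of $\delta$ pays for a small dilation. We remove a very thin band from $\S$, at little cost in index. We then contract the two remaining caps by a fixed factor. This frees a much wider band, which we fill with about $m^d$ bumps, each of which raises the index by one.

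\subsection{Cutting, gluing and dilating}
From here on constants may depend also on $\delta$ and $\delta'$. We write $q_{m,\delta}:=Q_{m+\delta}/m$ and
\[
\|f\|_m^2:=\|f\|^2+\frac{[f]^2}m,\qquad[f]^2:=\sum k\|f_k\|^2=\frac1{|\S|}\iint\frac{(f(x)-f(y))^2}{|x-y|^{d+1}} .
\]
The last identity is Douglas' formula, obtained by differentiating the Poisson integral of the unit ball of $\R^{d+1}$ at the boundary.

Thanks to positivity, small errors can be absorbed by increasing $\delta$.

\begin{lemma}\label{lem:absorb}
Let $0<\delta<\delta'<1$. There is $\eta>0$ such that, for $m$ large, every nonzero $f\in K$ with $q_{m,\delta}(f)\le\eta\|f\|_m^2$ belongs to $\X_m(\delta')$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:symbol}(a) and Lemma \ref{lem:wiener} give $q_{m,\delta}(f)\ge c\|f\|_m^2-CP(f)$. For small $\eta$ we deduce that $P(f)\ge c\|f\|_m^2$, with $c$ independent of $\eta$. When $\delta$ is replaced by $\delta'$ all the $\lambda_k$ decrease, and by Proposition \ref{prop:symbol}(c) those with $k\le m/2$ even decrease by at least $cm$. Hence $q_{m,\delta'}(f)\le q_{m,\delta}(f)-cP(f)\le(\eta-c)\|f\|_m^2$.
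\end{proof}

For a radial function $a\in C_c^\infty(\R^d)$ let $\hat a(\xi)=\int a(p)e^{-i\xi\cdot p}dp$. We regard $a$ and $\hat a$ as functions of the radius, and set
\[
T_{a,m}f(x):=m^d\int_\S a(m|x-y|)f(y)\,dy .
\]

\begin{lemma}\label{lem:zonal}
$T_{a,m}$ acts on harmonics of degree $k$ as multiplication by $\hat a(k/m)+o(1)$, where $o(1)\to0$ as $m\to+\infty$, uniformly in $k$.
\end{lemma}

This is proved in Section \ref{sec:symbols}. It allows us to replace $q_{m,\delta}$ by a simpler form. Indeed, Proposition \ref{prop:symbol}(c) can be written as
\begin{equation}\label{eq:ab}
\lambda_k/m=k/m+\alpha(k/m)+(-1)^k\beta(k/m)+O(m^{-1/2}),
\end{equation}
where $\alpha,\beta$ are continuous on $[0,\infty)$, vanish at infinity, and depend only on $\delta$. Such functions are uniform limits of Fourier transforms of radial functions in $C_c^\infty(\R^d)$. So, given $\eta>0$, there are $a$ and $b$, supported in some open ball $B_R$, such that the form
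\[
E_m(f):=\frac{[f]^2}m+\langle T_{a,m}f,f\rangle+\langle T_{b,m}f,\check f\rangle
\]
satisfies, for $m$ large,
\begin{equation}\label{eq:model}
|q_{m,\delta}(f)-E_m(f)|\le\tfrac\eta4\|f\|^2\qquad\text{for all }f\in H^{1/2}(\S).
\end{equation}

Next we define the dilations. Let $p\in\R^d$ be the stereographic coordinate on $\S$ for which $x_1=\frac{1-|p|^2}{1+|p|^2}$. If $f=(1+|p|^2)^{\frac{d-1}2}F(2p)$, the conformal covariance of the half-Laplacian (see \cite{B}) reads
\begin{equation}\label{eq:conformal}
[f]^2+\tfrac{d-1}2\|f\|^2=(2\pi)^{-d}\int_{\R^d}|\xi|\,|\hat F|^2 .
\end{equation}
For $t\in(0,1]$ let $D_tf$ be the function obtained by replacing $F$ with $t^{-d/2}F(\cdot/t)$.

For $\rho\in(0,1)$ let $\Omega_\rho$ be the union of the cap $\{|p|\le\rho\}$ and its antipodal cap. A function $f$ supported in $\Omega_\rho$ is uniquely written as $f(x)=f^+(x)+f^-(-x)$, with $f^\pm$ supported in $\{|p|\le\rho\}$. We set
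\[
\D_tf(x):=D_tf^+(x)+D_tf^-(-x).
\]
The map $\D_t$ is linear, continuous, equivariant and preserves positivity, and $\D_tf$ is supported in $\Omega_{t\rho}$.

\begin{lemma}\label{lem:surgery}
Let $0<\delta<\delta'<1$. There are $R>0$ and $\gamma\in(0,\frac12)$ with the following properties.
\begin{itemize}
\item[(a)] \emph{(Cutting)} Fix finitely many even Lipschitz functions $\chi_j\ge0$ with $\sum\chi_j^2=1$. For $m$ large, if $f\in\X_m(\delta)$ then $\chi_jf\in\X_m(\delta')$ for some $j$.
\item[(b)] \emph{(Gluing)} For $m$ large, if $h^1,\dots,h^J\in\X_m(\delta)$, with $J\ge1$ arbitrary, and the sets $\supp h^j\cup-\supp h^j$ have mutual distances at least $R/m$, then $\sum h^j\in\X_m(\delta')$.
\item[(c)] \emph{(Dilating)} Fix $\rho\in(0,1)$. For $m$ large, if $m'\ge m$ is odd and $t\in(0,1]$ satisfies
\[
(1-t^2)\rho^2\le\gamma,\qquad|tm'/m-1|\le\gamma,
\]
then $\D_t$ maps $\X_m(\delta,\Omega_\rho)$ into $\X_{m'}(\delta',\Omega_{t\rho})$.
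\end{itemize}
\end{lemma}

\begin{proof}
Take $\eta$ from Lemma \ref{lem:absorb}, and then $a,b,R$ as in \eqref{eq:model}.

(a) We use the IMS localization formula. Let
\[
L(x,y):=\sum_j(\chi_j(x)-\chi_j(y))^2\le C|x-y|^2 .
\]
Then $\sum_j\chi_j(x)\chi_j(y)=1-L/2$ and
\[
\sum_j\big(\chi_j(x)f(x)-\chi_j(y)f(y)\big)^2=(f(x)-f(y))^2+L(x,y)f(x)f(y).
\]
Since the $\chi_j$ are even, Schur's test gives $\sum E_m(\chi_jf)\le E_m(f)+Cm^{-1}\|f\|^2$. By \eqref{eq:model}, for $m$ large,
\[
\sum q_{m,\delta}(\chi_jf)<\eta\|f\|^2=\eta\sum\|\chi_jf\|^2 .
\]
So $q_{m,\delta}(\chi_jf)<\eta\|\chi_jf\|^2$ for some $j$, and Lemma \ref{lem:absorb} applies.

(b) Let $h=\sum h^j$. In $E_m(h)$, the cross terms coming from $T_{a,m}$ and $T_{b,m}$ vanish. Those coming from $[h]^2$ are nonpositive, because the $h^j$ are nonnegative with disjoint supports. Hence $E_m(h)\le\sum E_m(h^j)$, and \eqref{eq:model} gives $q_{m,\delta}(h)\le\frac\eta2\|h\|^2$. We apply Lemma \ref{lem:absorb} again.

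(c) Here $C$ is independent of $\rho$, $t$ and $\gamma$. If $f$ is supported in $\Omega_\rho$ and $m$ is large in terms of $\rho$, then
\begin{equation}\label{eq:split}
E_m(f)=\sum_\pm\Big(\frac{[f^\pm]^2}m+\langle T_{a,m}f^\pm,f^\pm\rangle\Big)+2\langle T_{b,m}f^+,f^-\rangle+O_\rho\big(\tfrac1m\big)\|f\|^2 .
\end{equation}
The same formula holds for $E_{m'}(\D_tf)$, and we compare the two term by term.

Let $\Phi\colon\S\to\S$ be the map $p\mapsto tp$, and let $\omega:=\frac{1+|p|^2}{1+t^2|p|^2}$. On $\{|p|\le\rho\}$ we have $1\le\omega\le1+\gamma$. The Jacobian of $\Phi$ is $(t\omega)^d$, and
\[
|\Phi x-\Phi y|=t\sqrt{\omega(x)\omega(y)}\,|x-y|,\qquad(D_tf^\pm)\circ\Phi=t^{-\frac d2}\omega^{-\frac{d-1}2}f^\pm .
\]
Thus $\|D_tf^\pm\|^2=\int\omega\,(f^\pm)^2$. Since $D_t$ multiplies \eqref{eq:conformal} by $1/t$, we get
\[
\Big|\frac{[D_tf^\pm]^2}{m'}-\frac{[f^\pm]^2}m\Big|\le C\Big(\gamma+\frac1m\Big)\|f^\pm\|_m^2 .
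\]
After the change of variables $\Phi$, the term $\langle T_{a,m'}D_tf^\pm,D_tf^\pm\rangle$ is the integral of $f^\pm(x)f^\pm(y)$ against
\[
(tm')^d\big(\omega(x)\omega(y)\big)^{\frac{d+1}2}\,a\big(tm'\sqrt{\omega(x)\omega(y)}\,|x-y|\big).
\]
This kernel differs from $m^da(m|x-y|)$ by at most $C\gamma m^d$, and both vanish for $|x-y|\ge2R/m$. By Schur's test the term changes by at most $C\gamma\|f\|^2$. The same holds for the term with $b$. Altogether,
\[
|E_{m'}(\D_tf)-E_m(f)|+\big|\|\D_tf\|_{m'}^2-\|f\|_m^2\big|\le\big(C\gamma+C_\rho/m\big)\|f\|_m^2 .
\]
Choose $\gamma$ small, and then $m$ large. If $q_{m,\delta}(f)<0$, then \eqref{eq:model} gives $q_{m',\delta}(\D_tf)\le\eta\|\D_tf\|_{m'}^2$, and Lemma \ref{lem:absorb} concludes the proof.
\end{proof}

\subsection{Bumps and thin bands}

\begin{lemma}[Bumps]\label{lem:bump}
If $\delta\in(\delta_n,1)$, there is $R_0$ such that $\X_m(\delta,\Omega_{R_0/m})\ne\emptyset$ for all large $m$.
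\end{lemma}

\begin{proof}
Pick $\delta_n<\delta^1<\delta^2<\delta$. Let $\gamma$ be given by Lemma \ref{lem:surgery} for the pair $(\delta^2,\delta)$, and put $\rho:=\sqrt\gamma$. Fix functions $\chi_j$ as in Lemma \ref{lem:surgery}(a), each supported in a rotated copy of $\Omega_\rho$.

By the definition of $\delta_n$, there are arbitrarily large $m_0$ admitting a solution with frequency in $(m_0,m_0+\delta^1)$. By monotonicity in $\mu$, this solution belongs to $\X_{m_0}(\delta^1)$. Fix such an $m_0$, large enough for Lemma \ref{lem:surgery}(a) and (c). After cutting and rotating we obtain $f\in\X_{m_0}(\delta^2,\Omega_\rho)$. Then $\D_{m_0/m}f\in\X_m(\delta,\Omega_{\rho m_0/m})$ for every odd $m\ge m_0$.
\end{proof}

\begin{lemma}[Thin bands]\label{lem:band}
For $r\in(0,1)$ and $m\ge1/r$ we have
\[
\ind\X_m(\delta,\{|x_1|\le r\})\le C\,r\,m^d,
\]
where $C$ depends only on $n$ and $\delta$.
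\end{lemma}

\begin{proof}
Let $f$ be in this set and let $h:=f-\check f$. Since $Q_\mu\ge0$ on even functions, $Q_\mu(h)\le4Q_\mu(f)<0$. So $h\ne0$, and $[h]^2\le Cm\|h\|^2$ by \eqref{eq:ab}.

Let $s\in(0,1)$. Consider the Voronoi cells of a maximal $s/m$-separated subset of $\S$, and let $V_1,\dots,V_J$ be those which meet the band. They have diameter at most $2s/m$ and measure at least $c(s/m)^d$, so $J\le Cr(m/s)^d$. If $h$ had zero mean on every $V_j$, we would get
\[
\|h\|^2=\sum_j\frac1{2|V_j|}\iint_{V_j\times V_j}(h(x)-h(y))^2\le C\frac sm[h]^2\le Cs\|h\|^2 .
\]
This is impossible if $s$ is small in terms of $n$ and $\delta$. Hence $f\mapsto(\int_{V_j}h)_{j}$ is an equivariant map into $\R^J\setminus\{0\}$, and we use (I1) and (I2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
Pick $\delta<\delta^1<\delta^2<\delta'$. Let $\gamma$ be given by Lemma \ref{lem:surgery} for $(\delta^1,\delta^2)$, and let $R$ be given by the same lemma for $(\delta^2,\delta')$. Put $t:=1-\gamma/2$ and write $\Omega_t=\{|x_1|\ge2s\}$, where $s>0$. Set $Y_0:=\X_m(\delta^2,\Omega_t)$.

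\textbf{Claim 1.} There is $c_0>0$ such that $\ind\X_m(\delta')\ge\ind Y_0+c_0m^d$ for $m$ large.

By Lemma \ref{lem:bump} and rotation invariance, we can find $h^1,\dots,h^J\in\X_m(\delta^2)$, with $J\ge c_0m^d$, which are supported in $\{|x_1|\le s\}$ and are separated as in Lemma \ref{lem:surgery}(b). Let $Y_j$ be the set of nonzero functions of the form
\[
f+g^1+\dots+g^j,\qquad f\in Y_0\cup\{0\},
\]
where each $g^i$ is a nonnegative multiple of either $h^i$ or $\check h^i$. These sets are invariant, and $Y_j\subset\X_m(\delta')$ by Lemma \ref{lem:surgery}(b). The inclusion $Y_{j-1}\to Y_j$ is homotopic to a constant through $(y,\sigma)\mapsto(1-\sigma)y+\sigma h^j$. By (I4), $\ind Y_J\ge\ind Y_0+J$, which proves the claim.

\textbf{Claim 2.} For each $r\in(0,\frac12)$ and $m$ large, $\ind\X_m(\delta)\le\ind Y_0+Crm^d$, with $C$ independent of $r$.

Take $\chi_1,\chi_2$ as in Lemma \ref{lem:surgery}(a), supported in $\{|x_1|\ge r\}=:\Omega_\rho$ and in $\{|x_1|\le2r\}$ respectively. The open invariant sets
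\[
U_j:=\{f\in\X_m(\delta):\chi_jf\in\X_m(\delta^1)\},\qquad j=1,2,
\]
cover $\X_m(\delta)$. By Lemma \ref{lem:surgery}(c) with $m'=m$, the equivariant map $f\mapsto\D_t(\chi_1f)$ sends $U_1$ into $Y_0$. The equivariant map $f\mapsto\chi_2f$ sends $U_2$ into $\X_m(\delta^1,\{|x_1|\le2r\})$. The claim follows from (I1), (I3) and Lemma \ref{lem:band}.

Since $c_0$ does not depend on $r$, we may choose $r$ with $Cr\le c_0/2$. The two claims then give the proposition, and with it Theorem \ref{thm:main}(b).
\end{proof}

\begin{remark}\label{rem:delta}
The number $\delta_n$ is the infimum of the $\delta\in(0,1)$ for which
\[
\int_{|\xi|>1}\sqrt{|\xi|^2-1}\,\big(|\hat U|^2+|\hat V|^2\big)+\int_{|\xi|<1}\sqrt{1-|\xi|^2}\,\Big(\frac{|\hat U|^2}\tau-\tau|\hat V|^2\Big)
\]
is negative for some compactly supported $U,V\in H^{1/2}(\R^{n-2})$ with $|V|\le U$. Indeed, given such a pair, let $f$ have components
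\[
f^\pm=m^{\frac d2}(1+|p|^2)^{\frac{d-1}2}(U\pm V)(2mp).
\]
By \eqref{eq:conformal}, \eqref{eq:split}, and \eqref{eq:model} with $\eta$ arbitrarily small, $q_{m,\delta}(f)$ converges to $2(2\pi)^{-d}$ times the expression above. If the expression is negative, then $\delta_n\le\delta$ by Proposition \ref{prop:var}(a). Conversely, if $\delta>\delta_n$, the functions built in Lemma \ref{lem:bump} have this form for one fixed nonzero pair. For this pair the expression is nonpositive, and it becomes negative when $\delta$ is increased.
\end{remark}

\section{Solutions with rotational symmetry}\label{sec:sym}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
An $N$-symmetric function on the circle contains only the modes $k\in N\Z$.

(a) If $N$ is even or $N>m$, none of these modes is negative, so $Q_\mu(f)=0$ forces $f=0$. If $N\le m$ is odd, then
\[
Q_\mu^*(1+\cos N\theta)=\frac{2\pi\tau}{w_0}-\frac\pi{\tau w_N}<0
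\]
for $\mu$ close to $m$, and Proposition \ref{prop:var}(b) applies.

(b) If $N>m/3$, the only negative mode is $k=N$. Let $f,f'$ be $N$-symmetric solutions with frequencies $\nu\le\nu'$ in $(m,m+1)$. Both $f_N$ and $f'_N$ are nonzero, so after rotating and rescaling $f$ we may assume $f_N=f'_N$. By \eqref{eq:weak} and monotonicity in the frequency,
\[
Q_{\nu'}(f-f')=Q_{\nu'}(f)-2\langle\Lambda_{\nu'}f',f\rangle\le Q_{\nu'}(f)\le Q_\nu(f)=0 .
\]
Since $f-f'$ has only positive modes, $f=f'$. Strict monotonicity then gives $\nu=\nu'$.

Now let $m/2<N<N'\le m$ be odd, and let $F(N'\theta)$ be a solution with frequency $\nu=\mu_{m,N'}$. We have $\lambda_{jN}(\nu)<\lambda_{jN'}(\nu)$ for all $j\ge1$. For $j=1$ this is the inequality $w_N>w_{N'}$. For $j\ge2$ it holds because $jN>m$ and $G$ is increasing. Hence
\[
Q_\nu(F(N\theta))<Q_\nu(F(N'\theta))=0 .
\]
By Proposition \ref{prop:var}(a) and uniqueness, $\mu_{m,N}<\mu_{m,N'}$. Finally, $(m/2,m]$ contains at least $(m+1)/4$ odd integers.

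(c) The solution of \cite[Theorem 1]{FS} is $m$-symmetric, so $\bar\mu_m=\mu_{m,m}$ by (b). The test functions in \eqref{eq:above} and \eqref{eq:fejer} are also $m$-symmetric, so the lower bounds they provide apply to $\mu_{m,m}$. The matching upper bound is contained in \eqref{eq:sharp}.
\end{proof}

\begin{remark}
By Theorem \ref{thm:sym}, a homogeneous solution in $\R^3$ with frequency in $(3,\frac72)$ is not $N$-symmetric for any $N\ge2$.
\end{remark}

\section{Computations with spherical harmonics}\label{sec:symbols}

\begin{proof}[Proof of Proposition \ref{prop:symbol}]
Let $Y(x')$ be a harmonic polynomial on $\R^{n-1}$, homogeneous of degree $k$. Put $a:=\frac{k-\mu}2$ and $b:=\frac{k+\mu+d}2$. By separation of variables, the $\mu$-homogeneous harmonic extension of $Y|_\S$ is given on the upper hemisphere by a multiple of
\[
Y(x')\ {}_2F_1\big(a,b;a+b+\tfrac12;1-x_n^2\big).
\]
By the connection formula \cite[15.3.6]{AS}, as $x_n\to0^+$ the hypergeometric factor equals
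\[
\sqrt\pi\,\Gamma(a+b+\tfrac12)\Big(\frac1{\Gamma(a+\frac12)\Gamma(b+\frac12)}-\frac{2x_n}{\Gamma(a)\Gamma(b)}\Big)+O(x_n^2).
\]
Therefore $\lambda_k=2G(a)G(b)$ for every $k$. The reflection formula for $\Gamma$ gives $G(a)=\tan(\pi a)\,G(\frac12-a)$. Since $m$ is odd, $\tan(\pi a)$ equals $1/\tau$ for even $k$ and $-\tau$ for odd $k$. This proves the formula for $\lambda_k$.

The bounds in (a) follow from \eqref{eq:G}. From $G(x+1)=(1+\frac1{2x})G(x)$ we also get
\[
\frac{w_{k+2}}{w_k}=\Big(1+\frac1{\mu+k+d}\Big)\Big(1+\frac1{\mu-k-1}\Big)^{-1}<1 .
\]

If $u$ and $u'$ are the extensions of $f=Y|_\S$ with homogeneities $\mu$ and $\mu'$, Green's identity on the hemisphere gives
\[
Q_\mu(f)-Q_{\mu'}(f)=(\mu'-\mu)(\mu+\mu'+d)\int_{\S^{n-1}_+}uu' .
\]
Thus $\|f\|^2\,\partial_\mu\lambda_k=-(2\mu+d)\int u^2<0$, which is the first part of (b).

Finally, by \eqref{eq:G}, both $w_k^2$ (for $k\le m$) and $\lambda_k^2$ (for $k>m$) equal $|k^2-m^2|+O(k+m)$, uniformly in $\delta$. So $w_k$, respectively $\lambda_k$, differs from $\sqrt{|k^2-m^2|}$ by $O(\sqrt m)$ when $k\le2m$, and by $O(1)$ when $k>2m$. This gives (c) and the second part of (b).
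\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zonal}]
Fix $x\in\S$ and let $Z_k$ be the zonal harmonic of degree $k$ with pole $x$ and $Z_k(x)=1$, so that $|Z_k|\le1$. By the Funk--Hecke formula, the eigenvalue in question is
\[
t_{k,m}=m^d\int_\S a(m|x-y|)Z_k(y)\,dy .
\]
It is enough to show that $t_{k,m}-\hat a(k/m)\to0$ along sequences with $m\to+\infty$ and $k/m\to\xi\in[0,+\infty]$.

If $\xi<\infty$, dilate normal coordinates at $x$ by the factor $m$. By elliptic estimates $Z_k$ converges locally uniformly to the radial solution of $\triangle Z+\xi^2Z=0$ in $\R^d$ with $Z(0)=1$. This is the average of the plane waves with wave vectors of length $\xi$, so $t_{k,m}\to\int aZ=\hat a(\xi)$.

If $\xi=\infty$, we use $\triangle_\S Z_k=-k(k+d-1)Z_k$ and integrate by parts, finding $|t_{k,m}|\le Cm^2/k^2\to0$. Since $\hat a(k/m)\to0$ as well, the proof is complete.
\end{proof}

\end{document}
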